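\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\rank}{rank}

\title{Optimal Hardness of Minimum Rank via Rank Condensers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{minimum rank problem} asks for a non-zero matrix of least rank in a given linear or affine space of $n\times n$ matrices. Any non-zero member is an $n$-approximation. We show that one can do essentially no better. Over every finite field and for every $\delta>0$, it is $\NP$-hard to distinguish minimum rank at most $n^\delta$ from minimum rank at least $n-n^{0.9}$. For affine spaces it is also $\NP$-hard to distinguish rank one from rank $n^{1-\delta}$.

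We then consider codes that are linear over an extension field, as used in rank-based cryptography. Gaborit and Z\'emor proved their minimum distance and decoding problems hard under randomized reductions, leaving a deterministic reduction open. We give one. Both problems are $\NP$-hard to approximate within $n^{1/2-\delta}$, and decoding is $\NP$-hard already for errors of rank two.

Our reductions resemble the method by which Forbes and Guruswami built dimension expanders: gain rank by tensoring, and control the ambient dimension with a rank condenser. To reach nearly full rank we adapt their condenser, proving that the folded Wronskian condenses Toeplitz matrices without a seed.
\end{abstract}

\section{Introduction}

Many computational tasks amount to finding a low-rank matrix that satisfies given linear equations. Examples include solving quadratic systems, decoding rank-metric codes, and attacking multivariate cryptosystems~\cite{KS99}. These are the linear-algebraic counterparts of the minimum distance and nearest codeword problems, with rank in place of Hamming weight.

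Two basic questions about their complexity have remained open. The first is how well the minimum rank can be approximated. The trivial factor is $n$, while for linear spaces only constant factors were, to our knowledge, known to be $\NP$-hard. The second concerns rank-metric codes that are linear over an extension field. For these, even exact decoding was known to be hard only under randomized reductions~\cite{GZ16}. We determine the exponent in the first question, and we give a deterministic reduction for the second.

The usual way to enlarge a gap in rank is to take tensor powers. This also enlarges the instance, so only a constant number of powers are affordable. Forbes and Guruswami~\cite{FG15} met the same obstacle in constructing dimension expanders. They overcame it by pairing the tensor product with a \emph{rank condenser}, a family of linear maps that shrinks the ambient space while keeping most of the rank. Our reductions resemble this pairing, and we use a condenser to reach nearly full rank. Their condensers have a seed, and writing down the output for every seed would undo the compression. We therefore develop a seedless version for the structured inputs that our reductions produce. No PCP machinery is used.

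\paragraph{Organization:} Sections~\ref{sec:minrank} and~\ref{sec:ext} describe the two problems, earlier work, and our results and ideas. Section~\ref{sec:seq} creates the gap, Section~\ref{sec:cond} constructs the condenser, and Section~\ref{sec:hard} combines them. Section~\ref{sec:exthard} treats extension fields.

\section{The Minimum Rank Problem}\label{sec:minrank}

\begin{definition}
Given $M_0,\ldots,M_D\in\F_q^{n\times n}$, write $M(x):=\sum_i x_iM_i$. The \textbf{linear minimum rank problem} is to find the least rank of a non-zero $M(x)$ with $x\in\F_q^{D+1}$. The \textbf{affine minimum rank problem} is to minimize $\rank M(x)$ subject to $x_0=1$.
\end{definition}

\subsection{Previous Work}

Buss, Frandsen and Shallit~\cite{BFS99} proved the affine problem $\NP$-hard and began the study of its approximability. Diagonal matrices carry Hamming-metric results over to rank. In this way the linear problem is $\NP$-hard within every constant factor~\cite{CW12}. Likewise, the recently announced polynomial-factor hardness of the binary nearest codeword problem~\cite{OpenAI26} applies to the affine problem over $\F_2$, with a small exponent.

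The closest work is that of Guruswami, Ren and Tang~\cite{GRT26}, which builds on Khot and Saket~\cite{KhS17}. For the linear problem in characteristic two, they turn an instance of size $s$ into a gap of $1$ versus $k$ in time $s^{O(\log k)}$. This excludes factors $n^{o(1/\log\log n)}$ provided that $\NP$ has no subexponential algorithms.

\subsection{Our Results}

\begin{theorem*}[Main Theorem, informal version of Theorem~\ref{thm:main}]
Over every finite field and for every $\delta>0$, in both the linear and the affine problem, it is $\NP$-hard to distinguish minimum rank at most $n^{\delta}$ from minimum rank at least $n-n^{0.9}$.
\end{theorem*}

\begin{corollary*}[Corollary~\ref{cor:one}]
In the affine problem it is $\NP$-hard to distinguish minimum rank $1$ from minimum rank at least $n^{1-\delta}$.
\end{corollary*}

For linear spaces our low-rank matrix does not have rank one. So we improve the approximation factor and the assumption of \cite{GRT26}, but we do not keep their rank-one promise in that case.

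We now explain the reduction. It starts from quadratic equations in a vector $z\in\F_q^s$. The moment matrices of \cite{GRT26} record a tensor power of $z$, which is too large for us. We first condense $z$ to two coordinates. View $z$ as an element $w\in\F_{q^s}$, as in \cite{KS99}, and keep the pair $(w,w^q)$. This is the folded Wronskian $f\mapsto(f(t),f(\omega t))$ with the Frobenius map in place of folding. It is lossless, in that $\F_q$-independent pairs of vectors stay independent. The $\ell$-th symmetric power of $(w,w^q)$ is just a geometric sequence of length $\ell+1$.

We impose linear equations on a few such sequences. If the quadratic system is unsatisfiable, then every non-zero solution of these equations contains a sequence with no short recurrence. The number of sequences depends only on $s$, so the gap grows linearly with $\ell$.

A sequence with no short recurrence yields a Toeplitz matrix of full rank. We are left with many Toeplitz matrices, one of which has high rank. A second condenser merges them into a single matrix of nearly full rank.

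\section{Rank-Metric Codes over Extension Fields}\label{sec:ext}

\begin{definition}
The \textbf{rank weight} of $c\in\F_{q^m}^n$ is the dimension of the $\F_q$-span of its coordinates. Given an $\F_{q^m}$-linear code, the \textbf{minimum rank distance problem} asks for the least weight of a non-zero codeword. The \textbf{rank syndrome decoding problem} asks for the least weight in a given coset. The field $\F_{q^m}$ is part of the input.
\end{definition}

These are special cases of the problems of Section~\ref{sec:minrank}, so they do not inherit their hardness. Gaborit and Z\'emor~\cite{GZ16} reduced the Hamming-metric problems to them by scaling each coordinate with a random element of $\F_{q^m}$. We remove the need for randomness with a different reduction.

\begin{theorem*}[Informal version of Theorem~\ref{thm:ext}]
Under deterministic reductions, both problems are $\NP$-hard to approximate within $n^{1/2-\delta}$. Deciding whether a coset has a word of weight at most two is $\NP$-complete.
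\end{theorem*}

Here we tensor the span of the coordinates with a fixed space of polynomials, and condense the tensor product to the ordinary product. A suitable choice of the fixed space makes this nearly lossless.

\section{Notation}

The field $\F_q$ is fixed, and all reductions are deterministic and many-one. We use Shoup's theorem~\cite{Shoup90} that an irreducible polynomial of degree $d$ over $\F_q$ can be found in deterministic time $\mathrm{poly}(d)$.

For a field $\E$, we write $\E[t]_{\le d}$ for the polynomials of degree at most $d$. We identify a sequence $\sigma=(\sigma_0,\ldots,\sigma_\ell)$ with the linear functional on $\E[t]_{\le\ell}$ given by $\sigma(t^e)=\sigma_e$. It is \textbf{$k$-recurrent} if there is a non-zero $\chi\in\E[t]_{\le k}$ with $\sigma(\chi u)=0$ for all $u\in\E[t]_{\le\ell-k}$.

\section{Constructions of Hard Spaces of Sequences}\label{sec:seq}

We begin with a standard source of hardness.

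\begin{lemma}\label{lem:quad}
Given quadratic forms in $\F_q[z_0,\ldots,z_{s-1}]$, it is $\NP$-hard to distinguish whether they have a common zero in $\F_q^s$ with $z_0=1$, or have no non-zero common zero in $\F_q^s$.
\end{lemma}
\begin{proof}
Take a circuit of NAND gates, with a variable $z_i$, $i\ge1$, for each wire. Use the form $z_i^2-z_iz_0$ for each wire, $z_iz_j+z_kz_0-z_0^2$ for each gate with inputs $i,j$ and output $k$, and $z_{\mathrm{out}}z_0-z_0^2$. If $z_0=0$ then all variables vanish. The zeros with $z_0=1$ are the accepting computations.
\end{proof}

By adding unused inputs we may assume that $s$ is large.

\begin{construction}\label{con:seq}
Fix a system as in Lemma~\ref{lem:quad} and an integer $k\ge1$. Let $\E:=\F_{q^s}$ have $\F_q$-basis $\beta_0,\ldots,\beta_{s-1}$, and define the linear forms
\[
w_j:=\sum_i\beta_i^{q^j}z_i\qquad(j\in\Z/s\Z).
\]
Let $r:=s\binom{s+1}{2}$. Choose a prime $\ell_0$ with $2rk<\ell_0\le4rk$ and a monic irreducible $G\in\F_q[t]$ of degree $\ell_0$. Put $\ell:=q\ell_0$.

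Consider tuples of $r$ sequences $\sigma_{j,\mu}\in\E^{\ell+1}$, indexed by $j\in\Z/s\Z$ and by the quadratic monomials $\mu$ in $z$. Extend $\sigma_{j,\mu}$ linearly to all quadratic forms $\mu$. Let $\mathcal S$ be the $\E$-linear space of tuples satisfying
\begin{align}
\sigma_{0,g}&=0&&\text{for every form $g$ of the system,}\tag{C1}\\
\sigma_{j,w_{j+1}z_i}(u)&=\sigma_{j,w_jz_i}(tu)&&\text{for all $i,j$ and $u\in\E[t]_{\le\ell-1}$,}\tag{C2}\\
\sigma_{j+1,\mu}(G^{q-1}u)&=\sigma_{j,\mu}(u(t^q))&&\text{for all $j,\mu$ and $u\in\E[t]_{\le\ell_0}$.}\tag{C3}
\end{align}
\end{construction}

The Moore matrix $(\beta_i^{q^j})$ is invertible, so the $w_j$ are a basis of the linear forms. The form $w_0$ maps $\F_q^s$ bijectively onto $\E$, and $w_j(a)=w_0(a)^{q^j}$ for $a\in\F_q^s$. Since $\ell_0$ is a prime larger than $s$, the polynomial $G$ remains irreducible over $\E$.

The factor $G^{q-1}$ is what allows us to treat linear spaces. Without it, (C3) would overlook some sequences supported on their last few positions, and such sequences have short recurrences.

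\begin{proposition}\label{prop:complete}
If the system has a zero $a\in\F_q^s$ with $a_0=1$, then there are non-zero $\lambda_j,\nu_j\in\E$, with $\nu_0=1$, such that $\sigma_{j,\mu}(u):=\nu_j\,\mu(a)\,u(\lambda_j)$ defines a tuple in $\mathcal S$.
\end{proposition}
\begin{proof}
Let $\lambda_j:=w_j(a)^{q-1}\ne0$. Then $w_{j+1}(a)=\lambda_jw_j(a)$ and $\lambda_{j+1}=\lambda_j^q$. Let $\nu_j:=\prod_{i=1}^jG(\lambda_i)^{1-q}$. As $G(\lambda_i)=G(\lambda_0)^{q^i}\ne0$, we have $\nu_s=G(\lambda_0)^{-q(q^s-1)}=1$. So $\nu_j$ depends only on $j$ modulo $s$. The three conditions now follow by substitution.
\end{proof}

For the converse we split sequences into local pieces. Let $\overline\E$ be the algebraic closure of $\E$. We say that $u\in\overline\E[t]_{\le d}$ vanishes to order $b$ at $\infty$ if $\deg u\le d-b$, and we let $u(\infty)$ be its coefficient of $t^d$. For $\lambda\in\overline\E\cup\{\infty\}$, a functional has \emph{order at most $b$ at $\lambda$} if it kills every polynomial that vanishes to order $b$ at $\lambda$. For $b=1$ these are the multiples of evaluation at $\lambda$. We use the dual form of Hermite interpolation.

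\begin{lemma}[Hermite interpolation]\label{lem:hermite}
Let $b_\lambda\ge0$ be integers with $\sum_\lambda b_\lambda\le d+1$. A functional on $\overline\E[t]_{\le d}$ kills all polynomials that vanish to order $b_\lambda$ at every $\lambda$ if and only if it equals $\sum_\lambda\tau^\lambda$, where $\tau^\lambda$ has order at most $b_\lambda$ at $\lambda$. The summands are unique.\qed
\end{lemma}

\begin{proposition}\label{prop:sound}
If $\mathcal S$ contains a non-zero tuple whose $r$ sequences are all $k$-recurrent, then the system has a non-zero common zero in $\F_q^s$.
\end{proposition}
\begin{proof}
\emph{Localizing.} Let $\chi\in\E[t]_{\le rk}$ be the product of the $r$ recurrence polynomials. Every $\sigma_{j,\mu}$ kills $\chi\cdot\E[t]_{\le\ell-rk}$. Extend scalars to $\overline\E$. Lemma~\ref{lem:hermite} gives
\[
\sigma_{j,\mu}=\sum_\lambda\sigma^\lambda_{j,\mu},
\]
where the order of $\sigma_{j,\mu}^\lambda$ at $\lambda$ is at most the multiplicity of $\lambda$ as a zero of $\chi$. These multiplicities, including the one at $\infty$, sum to $rk$. The polynomial $G\in\E[t]_{\le\ell_0}$ is non-zero at every zero of $\chi$, because it is monic and irreducible over $\E$ of degree $\ell_0>rk$.

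The map $\lambda\mapsto\lambda^q$ permutes $\overline\E\cup\{\infty\}$. If $u$ vanishes to order $b$ at $\lambda^q$, then $u(t^q)$ vanishes to order $qb$ at $\lambda$. So each side of (C3) is a sum of local functionals whose orders total at most $rk$. As $2rk<\ell_0$, uniqueness in Lemma~\ref{lem:hermite} gives, for every $\lambda$,
\begin{equation}\label{eq:local}
\sigma^{\lambda^q}_{j+1,\mu}(G^{q-1}u)=\sigma^\lambda_{j,\mu}(u(t^q))
\qquad\text{for all }u\in\overline\E[t]_{\le\ell_0}.
\end{equation}

\emph{Each piece is an evaluation.} Let $b$ be least such that every $\sigma^\lambda_{j,\mu}$ has order at most $b$ at $\lambda$. Then $1\le b\le rk$. Put $b':=\lceil b/q\rceil$. Suppose that $\lambda^q$ is a zero of $\chi$, and that $f\in\overline\E[t]_{\le\ell}$ vanishes there to order $b'$. Since $G(\lambda^q)\ne0$ and $b\le\ell_0$, there is a $u$ of degree at most $\ell_0$ such that $f-G^{q-1}u$ vanishes to order $b$ at $\lambda^q$. This $u$ vanishes to order $b'$ at $\lambda^q$, so $u(t^q)$ vanishes to order $b$ at $\lambda$. By \eqref{eq:local}, $\sigma^{\lambda^q}_{j+1,\mu}(f)=0$. Thus every piece has order at most $b'$, which forces $b=1$.

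We may therefore write $\sigma^\lambda_{j,\mu}(u)=c_j^\lambda(\mu)\,u(\lambda)$, where $c_j^\lambda$ is a linear functional on quadratic forms. By \eqref{eq:local}, if $c_j^\lambda\ne0$ then $c_{j+1}^{\lambda^q}$ is a non-zero multiple of it. Start from any non-zero piece and advance until $j\equiv0\pmod s$. This gives a point $\lambda$ with $c:=c_0^\lambda\ne0$, and every $c_j^{\lambda^{q^j}}$ is a non-zero multiple of $c$.

\emph{Decoding.} Evaluations at the zeros of $\chi$ are linearly independent on $\overline\E[t]_{\le\ell}$ and on $\overline\E[t]_{\le\ell-1}$. So (C1) and (C2) hold at each point separately. If $\lambda=\infty$, then (C2) says that $c(w_jz_i)=0$ for all $i,j$, contradicting $c\ne0$. So $\lambda$ is finite, and (C2) says that $c$ kills every quadratic multiple of the forms
\[
w_{j+1}-\lambda^{q^j}w_j\qquad(0\le j<s).
\]
Since $c\ne0$, these do not span all linear forms. They therefore have a common zero $a\in\overline\E^{\,s}\setminus\{0\}$. Such a zero is determined by $w_0(a)$, so it is unique up to scaling and $w_0(a)\ne0$. It follows that $c$ kills every quadratic form vanishing at $a$. Hence $c$ is a non-zero multiple of $\mu\mapsto\mu(a)$, and by (C1) the point $a$ is a zero of the system.

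As $w_s=w_0$, we have $\lambda\ne0$. Scale $a$ so that $w_0(a)^{q-1}=\lambda$. Induction gives $w_j(a)=w_0(a)^{q^j}$ for $0\le j\le s$, and the case $j=s$ shows that $w_0(a)\in\E$. The vector $a'\in\F_q^s$ with $w_0(a')=w_0(a)$ agrees with $a$ on every $w_j$. Thus $a=a'\in\F_q^s$.
\end{proof}

\section{Constructions of Seedless Rank Condensers}\label{sec:cond}

For $S=\sum_eS[e]\,t^e\in\E[t]_{\le2n-2}$, let $T(S)$ be the Toeplitz matrix $(S[n-1+a-c])_{0\le a,c<n}$. It maps $p\in\E[t]_{\le n-1}$ to the coefficients of $t^{n-1},\ldots,t^{2n-2}$ in $Sp$.

We want to condense a row of $R$ such matrices to one square matrix. The condenser of \cite{FS12,GK16,FG15} evaluates the folded Wronskian $(p(t),p(\omega t),\ldots)$ at a seed $t=\alpha$. We leave $t$ as a variable, and keep only the folds indexed by a parabola.

\begin{construction}\label{con:cond}
Let $R\ge1$, $0<\eps\le1$ and $n\ge(21R/\eps)^4$. Let $\omega\in\E$ have multiplicative order at least $n$. Put $\Lambda:=\lceil36R^2/\eps\rceil$ and $L:=\Lambda+R^2$. For $v=(v',v'')\in\Z^2$ let $\gamma_v:=\omega^{v'+Lv''}$, and let $v_b:=(b,b^2)$. Define
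\[
\mathrm{Con}(S_1,\ldots,S_R):=\sum_{b=1}^RT(S_b)\cdot\mathrm{diag}(1,\gamma_{v_b},\ldots,\gamma_{v_b}^{n-1}).
\]
\end{construction}

The analysis uses interpolation, in the manner of linear-algebraic list decoding~\cite{GW13}. The parabola makes every block a leading term in some direction.

\begin{theorem}\label{thm:cond}
In the setting of Construction~\ref{con:cond}, if some $T(S_b)$ has rank greater than $(1-\eps/6)n$, then $\mathrm{Con}(S_1,\ldots,S_R)$ has rank greater than $(1-\eps)n$.
\end{theorem}
\begin{proof}
Suppose that the kernel of $\mathrm{Con}(S_1,\ldots,S_R)$ has dimension at least $\eps n$. We show that every $T(S_b)$ has a kernel of dimension at least $\eps n/6$.

Let $\Phi:=\{0,\ldots,\Lambda-1\}^2$, $\Psi:=\{0,\ldots,L-1\}^2$ and $U:=L^2$. Then $\Phi+v_b\subseteq\Psi$ for every $b$, and the $\gamma_v$ with $v\in\Psi$ are exactly $1,\omega,\ldots,\omega^{U-1}$. Since $L\le38R^2/\eps$, we also have
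\begin{equation}\label{eq:params}
n\ge120U/\eps^2
\qquad\text{and}\qquad
U/\Lambda^2\le1+3R^2/\Lambda\le1+\eps/12.
\end{equation}

\emph{Choosing kernel vectors.} For $p$ in the kernel there is a unique $\bar p$ of degree at most $n-2$ with
\begin{equation}\label{eq:kernel}
\sum_bS_b(t)\,p(\gamma_{v_b}t)\equiv\bar p(t)\pmod{t^{2n-1}}.
\end{equation}
Let $g:=\lfloor\eps n/3\rfloor$, so that $g\ge\eps n/4\ge U$. Requiring $p$ and $\bar p$ to have degree less than $n-g$ imposes at most $2g$ linear conditions. This leaves a space of dimension at least $g$, whose non-zero members have at least $g$ different orders of vanishing at $0$.

Sort these orders and form $\lfloor g/U\rfloor$ disjoint groups of $U$ consecutive ones. In some group the orders differ by at most $n/\lfloor g/U\rfloor\le8U/\eps$. We obtain $p_1,\ldots,p_U$ in this space with distinct orders $o_i\in[o,o+\kappa]$, where $o=\min_io_i$ and $\kappa\le8U/\eps$ is an integer. By \eqref{eq:kernel}, $t^o$ divides each $\bar p_i$ as well.

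Consider the folded Wronskian $W:=(p_i(\gamma_vt)/t^{o_i})_{i\le U,\,v\in\Psi}$. At $t=0$ it is, up to non-zero row factors, the Vandermonde matrix of the distinct elements $\omega^{o_i}$. So $W$ is invertible over $\E[[t]]$.

\emph{Interpolation.} Let $h:=\lfloor U(n-g-o)/\Lambda^2\rfloor+1$. We seek polynomials $A_v$ for $v\in\Psi$ and $B_v$ for $v\in\Phi$, of degree less than $h$ and not all zero, such that
\begin{equation}\label{eq:interp}
\sum_{v\in\Phi}B_v(t)\,\bar p_i(\gamma_vt)=\sum_{v\in\Psi}A_v(t)\,p_i(\gamma_vt)\qquad(1\le i\le U).
\end{equation}
Both sides are divisible by $t^o$ and have degree less than $h+n-g$. So there are at most $U(h+n-g-o)$ homogeneous equations, which is fewer than the $(U+\Lambda^2)h$ unknowns. A solution therefore exists. Some $B_v$ is non-zero, since $W$ is invertible. Set $B_v:=0$ for $v\notin\Phi$.

Substitute \eqref{eq:kernel} into \eqref{eq:interp} and collect the multiplier of each $p_i(\gamma_vt)$. Divide the $i$-th congruence by $t^{o_i}$ and invert $W$. For every $v\in\Psi$ this yields
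\begin{equation}\label{eq:coeff}
\sum_bB_{v-v_b}(t)\,S_b(\gamma_{v-v_b}t)\equiv A_v(t)\pmod{t^{2n-1-o-\kappa}}.
\end{equation}

\emph{Isolating a block.} Fix $b$, and let $\varphi(v',v''):=2bv'-v''$. Then $\varphi(v_b)-\varphi(v_{b'})=(b-b')^2$. Among the $v$ with $B_v\ne0$, let $v^*$ maximize $\varphi$. At $v=v^*+v_b$, only the $b$-th term on the left of \eqref{eq:coeff} survives. Replacing $t$ by $\gamma_{v^*}^{-1}t$, we get polynomials $A$ and $B\ne0$ of degree less than $h$ with
\[
BS_b\equiv A\pmod{t^{2n-1-o-\kappa}}.
\]
For $o+\kappa\le e\le n-1-h$, the polynomials $t^eA$ and $t^eB$ have degree at most $n-2$, and $t^eBS_b\equiv t^eA\pmod{t^{2n-1}}$. So these $t^eB$ are independent vectors in the kernel of $T(S_b)$. By \eqref{eq:params}, their number is at least
\[
n-h-o-\kappa\ \ge\ g-\frac{\eps n}{12}-1-\kappa\ \ge\ \frac{\eps n}{4}-2-\frac{8U}{\eps}\ \ge\ \frac{\eps n}{6}.\qedhere
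\]
\end{proof}

\section{Hardness of Minimum Rank}\label{sec:hard}

To pass from sequences to matrices we cut them into windows. For $\sigma\in\E^{\ell+1}$ and $0\le i\le\ell-2n+2$, the \emph{window at offset $i$} is $S=\sum_{e=0}^{2n-2}\sigma_{i+e}t^e$. Reversing the columns of $T(S)$ gives the Hankel matrix $H_i:=(\sigma_{i+a+c})_{0\le a,c<n}$. The matrices $H_i$ and $H_{i+1}$ share $n-1$ rows, so their ranks differ by at most one. We need a finite version of Kronecker's criterion for recurrences.

\begin{lemma}\label{lem:kron}
Let $\ell\ge2n$. If every $H_i$ is singular, then $\sigma$ is $2n$-recurrent.
\end{lemma}
\begin{proof}
A \emph{run} of a non-zero polynomial $p$ is an interval of integers $e\ge0$ for which $\sigma(t^ep)$ is defined and zero. As $H_0$ is singular, some $p$ of degree less than $n$ has a run of length $n$. Choose such a $p$ of least degree $d$, and extend the run to a maximal one, $[i_0,i_1]$. Minimality gives $p(0)\ne0$.

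We claim that $i_1>\ell-n$. Suppose not, and put $i:=i_1-n+2>i_0$. Then $H_i$ is defined, and $\sigma(t^{i_1+1}p)\ne0$. View $H_i$ as the map $f\mapsto(\sigma(t^{i+a}f))_{0\le a<n}$, written in the basis
\[
1,t,\ldots,t^{d-1},\ p,tp,\ldots,t^{n-1-d}p.
\]
The column of $t^cp$ has its first non-zero entry in row $n-1-c\ge d$. Since $H_i$ is singular, we get that $d\ge1$ and that the top left $d\times d$ block is singular. So some non-zero $f$ of degree $d'<d$ has $\sigma(t^ef)=0$ for $i\le e<i+d$.

On $[i_0,i_1+d-d']$, the sequence $e\mapsto\sigma(t^ef)$ obeys the recurrence given by $p$. Both extreme coefficients of $p$ are non-zero, and the sequence has $d$ consecutive zeros, so it vanishes on this whole interval. This contradicts the choice of $p$ and proves the claim.

The same argument for the reversed sequence gives $i_0<n-d$. Thus $t^{i_0}p$ has degree less than $n$ and has a run containing $[0,\ell-2n]$.
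\end{proof}

\begin{theorem}\label{thm:main}
Fix $\F_q$ and $0<\delta<1$. Given $M_0,\ldots,M_D\in\F_q^{N\times N}$ with $D\le N^{1+\delta}$, it is $\NP$-hard to distinguish the following cases.
\begin{itemize}
\item \textsc{Yes}: some $x\in\F_q^{D+1}$ with $x_0=1$ has $1\le\rank M(x)\le N^\delta$.
\item \textsc{No}: every non-zero $x\in\F_q^{D+1}$ has $\rank M(x)\ge N-N^{0.9}$.
\end{itemize}
\end{theorem}
\begin{proof}
Start from a system as in Lemma~\ref{lem:quad}, with $s$ large. Fix an integer $C\ge\max\{130,7/\delta\}$, and put $n:=s^C$, $N:=sn$ and $\eps:=1/\lceil N^{0.1}\rceil$. Apply Construction~\ref{con:seq} with $k=2n$, so that $r\le s^3$ and $\ell\le8qrn$.

From each of the $r$ sequences of a tuple $\tau\in\mathcal S$, take the windows whose offsets are multiples of $\Delta:=\lfloor\eps n/6\rfloor$. This gives $R=O(s^6/\eps)$ polynomials $S_1,\ldots,S_R$. We have $(21R/\eps)^4=O(s^{24}N^{0.8})$, which is at most $n$ for large $s$. Fewer than $n^2$ non-zero elements of $\E$ have order less than $n$, and $q^s>n^2+1$, so we can find $\omega$ by trial. Thus Construction~\ref{con:cond} applies.

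Replace each entry of $\mathrm{Con}(S_1,\ldots,S_R)$ by its $s\times s$ multiplication matrix over $\F_q$, and call the result $\mathcal M(\tau)\in\F_q^{N\times N}$. This multiplies the rank by exactly $s$, and $\mathcal M$ is $\F_q$-linear.

By linear algebra, write the set of tuples in $\mathcal S$ with $\sigma_{0,z_0^2}(1)=1$ as
\[
\tau_0+\mathrm{span}_{\F_q}\{\tau_1,\ldots,\tau_D\},
\]
where $\tau_0,\ldots,\tau_D$ are independent over $\F_q$. Output $M_i:=\mathcal M(\tau_i)$. If the set is empty, then by Proposition~\ref{prop:complete} the system has no zero with $z_0=1$, and we output $D=0$ and $M_0=I$. We have $D\le sr(\ell+1)=O(s^6N)$, which is at most $N^{1+\delta}$ for large $s$. The reduction runs in polynomial time.

\emph{Completeness.} Take the tuple of Proposition~\ref{prop:complete}, which has $\sigma_{0,z_0^2}(1)=1$. Every column of every $T(S_b)$ is a multiple of one of the $s$ vectors $(1,\lambda_j,\ldots,\lambda_j^{n-1})$. So $\mathcal M(\tau)$ has rank at most $s^2\le N^\delta$. The $c$-th diagonal entry of $\mathrm{Con}(S_1,\ldots,S_R)$ is $\sum_bS_b[n-1]\,\gamma_{v_b}^c$. Some $S_b[n-1]$ is non-zero, the $\gamma_{v_b}$ are distinct, and $R\le n$. By the Vandermonde determinant, the matrix is non-zero.

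\emph{Soundness.} Suppose that the system has no non-zero common zero, and let $\tau\in\mathcal S$ be non-zero. By Proposition~\ref{prop:sound}, one of its sequences is not $2n$-recurrent. By Lemma~\ref{lem:kron}, that sequence has a window of rank $n$. Some chosen offset is at distance less than $\Delta$ from it, so some $T(S_b)$ has rank greater than $(1-\eps/6)n$. Theorem~\ref{thm:cond} gives $\rank\mathcal M(\tau)>(1-\eps)N\ge N-N^{0.9}$.
\end{proof}

\begin{corollary}\label{cor:one}
Fix $\F_q$ and $0<\delta<1$. For affine spaces of $n\times n$ matrices, it is $\NP$-hard to distinguish whether some member has rank one or all members have rank at least $n^{1-\delta}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\delta/3$, and let $\rho:=\lfloor N^{\delta/3}\rfloor$ and $n:=\rho N$. Consider the $\rho\times\rho$ block matrices $X$ whose diagonal blocks sum to some $M(x)$ with $x_0=1$. They form an affine space. In the \textsc{Yes} case, write $M(x)=\sum_{i\le\rho}u_iv_i^{\top}$. Stacking the $u_i$ and the $v_i$ gives a member $X=uv^\top$ of rank one. In the \textsc{No} case, $\rho\cdot\rank X\ge N/2$, so $\rank X\ge n^{1-\delta}$ for large $N$.
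\end{proof}

\section{Hardness over Extension Fields}\label{sec:exthard}

\begin{construction}\label{con:ext}
Let $M_0,\ldots,M_D\in\F_q^{N\times N}$. For $0\le a<N$ put $e_a:=a+2Na^2<2N^3$, and let $\theta(t)$ be the row vector $(t^{e_a})_a$. Let $\K=\F_q(\xi)$ have degree $m:=2N^4$ over $\F_q$. Define the $\K$-linear code
\[
\mathcal C:=\{(x,\ \theta(\xi)M(x)):x\in\K^{D+1}\}\subseteq\K^{D+1+N}.
\]
\end{construction}

We first show that multiplying by $\theta$ condenses a tensor product with little loss. The exponents form a Sidon set, a device also used to build Sidon spaces~\cite{RRT18}.

\begin{lemma}\label{lem:sidon}
Let $u_1,\ldots,u_w\in\F_q[t]$ be non-zero with distinct degrees. The $\F_q$-linear map from $(\F_q^N)^w$ to $\F_q[t]$ given by $(f_1,\ldots,f_w)\mapsto\sum_iu_i\,\theta f_i$ has a kernel of dimension at most $\binom w2$.
\end{lemma}
\begin{proof}
For $a\ne b$, the difference $e_a-e_b=(a-b)(1+2N(a+b))$ determines $a-b$ by its residue modulo $2N$, and then determines $a+b$. So distinct translates of $\{e_a\}_a$ share at most one element. The image therefore contains polynomials $u_it^{e_a}$ of at least $wN-\binom w2$ different degrees.
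\end{proof}

The second part of the next proposition resembles Amitsur's bound for locally linearly dependent operators~\cite{Amitsur65}. Here dependence is assumed only at the single vector $\theta(\xi)$.

\begin{proposition}\label{prop:ext}
The code of Construction~\ref{con:ext} has the following properties.
\begin{enumerate}
\item If $x\in\F_q^{D+1}$, then its codeword has rank weight at most $1+\rank M(x)$.
\item If a codeword with $x_l\ne0$ has rank weight $w$, then some $y\in\F_q^{D+1}$ with $y_l\ne0$ has $\rank M(y)\le\binom{w+1}{2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the first part, each coordinate lies either in $\F_q$ or in the image under $\theta(\xi)$ of the column space of $M(x)$.

For the second part, write the codeword as $\sum_{i\le w}u_i\,(y^{(i)},v^{(i)})$, with $u_i\in\K$ and $(y^{(i)},v^{(i)})\in\F_q^{D+1+N}$. Then, at $t=\xi$,
\begin{equation}\label{eq:ext}
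\sum_iu_i\bigl(\theta(t)M(y^{(i)})-v^{(i)}\bigr)=0
\qquad\text{and}\qquad
\sum_iu_i\,y^{(i)}_l\ne0.
\end{equation}
The existence of such $u_i$ says that the rank of an $N\times w$ matrix increases when a constant row is appended. All minors of both matrices are polynomials in $\F_q[t]$ of degree less than $m$. Such a polynomial vanishes at $\xi$ only if it is zero. So \eqref{eq:ext} is also solvable over $\F_q(t)$, and hence with $u_i\in\F_q[t]$.

For this solution, the coordinates of $\sum_iu_i(y^{(i)},v^{(i)})$ span an $\F_q$-space of dimension at most $w$. Expand the vector again in a basis of that space with distinct degrees. After renaming, \eqref{eq:ext} holds with at most $w$ polynomials $u_i$ of distinct degrees.

The column vectors $f\in\F_q^N$ orthogonal to all $v^{(i)}$ form a space of codimension at most $w$. For each of them, \eqref{eq:ext} places $(M(y^{(i)})f)_i$ in the kernel of Lemma~\ref{lem:sidon}. So every $M(y^{(i)})$ has rank at most $w+\binom w2=\binom{w+1}2$. Finally, \eqref{eq:ext} shows that some $y^{(i)}_l$ is non-zero.
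\end{proof}

\begin{theorem}\label{thm:ext}
Fix $\F_q$ and $0<\delta<1/4$. For $\F_{q^m}$-linear codes of length $n$, with $m\le\mathrm{poly}(n)$, it is $\NP$-hard to distinguish
\begin{enumerate}
\item minimum rank distance at most $n^\delta$ from at least $n^{1/2-\delta}$;
\item least weight in a given coset at most $n^\delta$ from at least $n^{1/2-\delta}$;
\item least weight in a given coset at most $2$ from at least $n^{1/4-\delta}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Construction~\ref{con:ext} to the instances of Theorem~\ref{thm:main} with $\delta/2$. The length satisfies $N\le n\le3N^{1+\delta/2}$. By Proposition~\ref{prop:ext}, in the \textsc{Yes} case some codeword with $x_0=1$ has weight at most $1+N^{\delta/2}$. In the \textsc{No} case, the weight $w$ of every non-zero codeword satisfies $w^2\ge\binom{w+1}2\ge N/2$. For large $N$ this proves the first claim. The codewords with $x_0=1$ form a coset of the subcode $x_0=0$, which proves the second.

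For the third, use the same coset for the instances of Corollary~\ref{cor:one}. If their matrices are $N\times N$, then $D\le N^2$ and $n\le3N^2$. The least weight is at most $2$ in one case, and at least $N^{(1-\delta)/2}\ge n^{1/4-\delta}$ in the other.
\end{proof}

\section{Open Questions}

\begin{enumerate}
\item For \emph{linear} spaces, is it $\NP$-hard to distinguish rank one from rank $n^{\Omega(1)}$? The proof of Corollary~\ref{cor:one} does not apply, as it leaves the off-diagonal blocks free.
\item Does Theorem~\ref{thm:main} hold over the real or complex numbers? Theorem~\ref{thm:cond} does, but Section~\ref{sec:seq} relies on the Frobenius map.
\item Can the exponent $1/2$ in Theorem~\ref{thm:ext} be raised to $1$? Can one take $m=O(n)$?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Amitsur65} S.~A. Amitsur. Generalized polynomial identities and pivotal monomials. \emph{Trans. Amer. Math. Soc.} 114, 1965.
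\bibitem{BFS99} J.~Buss, G.~Frandsen and J.~Shallit. The computational complexity of some problems of linear algebra. \emph{J. Comput. Syst. Sci.} 58, 1999.
\bibitem{CW12} Q.~Cheng and D.~Wan. A deterministic reduction for the gap minimum distance problem. \emph{IEEE Trans. Inf. Theory} 58, 2012.
\bibitem{FG15} M.~Forbes and V.~Guruswami. Dimension expanders via rank condensers. \emph{RANDOM}, 2015.
\bibitem{FS12} M.~Forbes and A.~Shpilka. On identity testing of tensors, low-rank recovery and compressed sensing. \emph{STOC}, 2012.
\bibitem{GZ16} P.~Gaborit and G.~Z\'emor. On the hardness of the decoding and the minimum distance problems for rank codes. \emph{IEEE Trans. Inf. Theory} 62, 2016.
\bibitem{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica} 36, 2016.
\bibitem{GRT26} V.~Guruswami, X.~Ren and S.~Tang. Strong inapproximability for a promise rank problem. arXiv:2605.11545, 2026.
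\bibitem{GW13} V.~Guruswami and C.~Wang. Linear-algebraic list decoding for variants of Reed--Solomon codes. \emph{IEEE Trans. Inf. Theory} 59, 2013.
\bibitem{KhS17} S.~Khot and R.~Saket. Hardness of coloring 2-colorable 12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. \emph{SIAM J. Comput.} 46, 2017.
\bibitem{KS99} A.~Kipnis and A.~Shamir. Cryptanalysis of the HFE public key cryptosystem by relinearization. \emph{CRYPTO}, 1999.
\bibitem{OpenAI26} OpenAI. Manuscript on polynomial-factor hardness of the closest vector and nearest codeword problems, 2026. Cited from memory. That reduction also decodes power sums through Hankel matrices, an idea used in Section~\ref{sec:seq}. None of our proofs depends on it.
\bibitem{RRT18} R.~Roth, N.~Raviv and I.~Tamo. Construction of Sidon spaces with applications to coding. \emph{IEEE Trans. Inf. Theory} 64, 2018.
\bibitem{Shoup90} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.
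\end{thebibliography}

\end{document}
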